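# Squarefree and $k$-free integers in short intervals and short progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(X,X+X^\theta]$ contains the expected number of squarefree integers for every $\theta>(2-\sqrt2)/4=0.14644\ldots$. The previous record exponent was $0.19997\ldots$. For $k$-free integers we obtain the exponent $\frac12(1-\sqrt{1-1/k})\sim 1/(4k)$ in place of $1/(2k+1)$. The results also hold in short arithmetic progressions whose modulus has small radical. The proof is a hybrid $p$-adic/Archimedean determinant argument.

## 1. Introduction

An integer is *$k$-free* if it is not divisible by the $k$th power of any prime. A classical problem asks for which $\theta$ the interval $(X,X+X^\theta]$ contains a $k$-free integer for all large $X$. Conjecturally every $\theta>0$ works. For $k=2$, Granville [Gr] deduced this from the $abc$ conjecture.

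### Previous results

- Halberstam and Roth [HR] obtained $\theta>1/(2k)$ in 1951.
- For $k=2$, Filaseta and Trifonov [FT] obtained $\theta>1/5$ in 1992. Pandey [P1] was the first to go below $1/5$. His explicit version [P2] gives $\theta>1/5-2/90935$.
- For $k\ge3$ the record is Trifonov's $\theta>1/(2k+1)$, from 1995 [Tr].
- For squarefree $n\le X$ in progressions to sufficiently smooth moduli $q$, Mangerel [Ma] proved an asymptotic formula for $q\le X^{3/4-\varepsilon}$. He reached $q\le X^{196/261-\varepsilon}$ when $q$ is also squarefree.

### New results

Let
$$\theta_k=\tfrac12\Big(1-\sqrt{1-1/k}\Big)$$
be the smaller root of $4k\theta(1-\theta)=1$. Write $\operatorname{rad}(q)$ for the product of the primes dividing $q$.

**Theorem 1.** *Let $k\ge2$ and $\theta>\theta_k$. There is $\delta=\delta(k,\theta)>0$ with the following property. If $a,q,H$ are positive integers with*
$$(a,q)=1,\qquad a+qH\le x,\qquad H\ge x^\theta,\qquad \operatorname{rad}(q)\le x^\delta,$$
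*then*
$$\#\{0\le v<H:\ a+qv\text{ is $k$-free}\}=H\prod_{p\nmid q}(1-p^{-k})+O_{k,\theta}(Hx^{-\delta}).$$

| $k$ | previous exponent for intervals | $\theta_k$ |
|---|---|---|
| $2$ | $0.19997\ldots$ | $0.14644\ldots$ |
| $3$ | $0.14285\ldots$ | $0.09175\ldots$ |
| $4$ | $0.11111\ldots$ | $0.06698\ldots$ |
| large | $\sim 1/(2k)$ | $\sim 1/(4k)$ |

The following statements are special cases of Theorem 1, applied with a slightly smaller $\theta$.

**Corollary 2.** *Fix $k\ge 2$, $\theta_k<\theta<1$ and an integer $b\ge2$.*

1. *The interval $(X,X+X^\theta]$ contains $(1+o(1))X^\theta/\zeta(k)$ $k$-free integers.*
2. *The $k$-free integers up to $X$ are asymptotically equidistributed among the reduced classes modulo $q=b^K$, uniformly for $q\le X^{1-\theta}$. In particular, the least squarefree number in each such class is $O_{b,\varepsilon}(q^{4-2\sqrt2+\varepsilon})$.*
3. *Let $N$ be large, and let $K_1,K_2\ge1$ satisfy $K_1+K_2\le(1-\theta)N$. One may prescribe the first $K_1$ and the last $K_2$ base-$b$ digits of an $N$-digit $k$-free integer, provided that the first digit is nonzero and the last is coprime to $b$.*

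Section 7 gives an application to moments of gaps. We do not prove the full conjecture that every $\theta>0$ works.

Theorem 1 follows from a bound for the set
$$\mathcal P=\{(d,s)\in\mathbb N^2:\ D\le d<2D,\ \ d^ks=a+qv\text{ for some integer }0\le v<H\}.$$

**Theorem 3.** *Let $k\ge2$ and $\varepsilon>0$. There is $\kappa=\kappa(k,\varepsilon)>0$ with the following property. Let $D\ge1$, and let $a,q,H$ be positive integers with $(a,q)=1$, $a+qH\le x$, $H\le x^{1/2}$ and $\operatorname{rad}(q)\le x^\kappa$. Define $\lambda\in[\frac12,1]$ by $x^\lambda=x/H$. Then*
$$\#\mathcal P\ll_{k,\varepsilon}x^{\frac1{4k\lambda}+\varepsilon}\Big(1+\frac H{D^{k-1}}\Big).$$

### The method and its sources

The starting point is the proof by Johnston and Kerr [JK] that there are infinitely many squarefree palindromes. Following Cilleruelo, Luca and Shparlinski [CLS], they fix digits at both ends of a number, which leads to the set $\mathcal P$ with $k=2$ and $q=b^K$. Their key idea is to use the $p$-adic and the Archimedean closeness of $d^2s$ to a fixed number simultaneously.

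We keep this idea, but replace their van der Corput process by determinants of high order. The two kinds of closeness then enter only through their product $x^\lambda$ (Lemma 8).

The determinant method is due to Bombieri and Pila [BP]. Its $p$-adic and approximate forms are due to Heath-Brown [HB1, HB2]; see also Reuss [Re]. We phrase it in terms of lattices of polynomials, as in Coppersmith [Co]. Our use of a chain of scales is in the spirit of Salberger [Sa].

The determinant method covers $\mathcal P$ by about $x^{1/(4k\lambda)}$ boxes, in each of which the points lie on an auxiliary curve. The difficulty is that one curve may carry many points. To handle this, we stop at the *largest* box in which some polynomial has height below $1$. That height is then close to $1$, and a volume inequality (Lemma 9) bounds the number of points in the box. The bound is just strong enough that the auxiliary curves cost nothing in the final exponent. Curves that are linear in $s$ are treated separately, using the derivative trick familiar from function fields (Lemma 6).

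## 2. Notation and the deduction of Theorem 1

*Proof of Theorem 1, assuming Theorem 3.* We may assume that $\theta<1/3$ and that $x$ is large. By splitting the range of $v$ into blocks, we may also assume $x^\theta\le H\le4x^\theta$. Put
$$\eta=\theta-\frac1{4k(1-\theta)}>0,\qquad Z=Hx^{-\eta/4}.$$
The indicator function of the $k$-free integers $n$ is $\sum_{d^k\mid n}\mu(d)$. For $n=a+qv$, only $d$ coprime to $q$ occur. The terms with $d\le Z$ contribute
$$\sum_{\substack{d\le Z\\ (d,q)=1}}\mu(d)\Big(\frac H{d^k}+O(1)\Big)=H\prod_{p\nmid q}(1-p^{-k})+O(Z+H/Z),$$
and this error is $O(Hx^{-\eta/4})$. By Theorem 3 with $\varepsilon=\eta/2$, each dyadic range with $D\ge Z$ contributes
$$\ll Hx^{-\eta/2}(1+H/Z)\ll Hx^{-\eta/4}.$$
There are $O(\log x)$ such ranges, so we may take $\delta=\min(\kappa,\eta/5)$. ∎

Sections 3–6 prove Theorem 3. We assume that $0<\varepsilon<1/2$ and that $x$ is sufficiently large in terms of all fixed parameters. We also assume $\mathcal P\neq\emptyset$, so that $D^k\le x$. Put
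$$E=1+H/D^{k-1}.$$
Every $(d,s)\in\mathcal P$ has $d^k\le x$, $s\le x$ and $(d,q)=1$. The value of $d$ determines $v$ modulo $d^k$. Hence
$$\text{each value of $d$ occurs in at most $E$ points of $\mathcal P$.}\tag{1}$$

We also regard $n=d^ks$ and $v=(d^ks-a)/q$ as elements of $\mathbb Q[d,s]$. Give the monomial $d^is^j$ the *weight* $i+kj$. The weight of a nonzero polynomial is the largest weight of its monomials. Weights add under multiplication, and the total degree is at most the weight.

Let $V_W\subset\mathbb Q[d,s]$ be the space of polynomials of weight at most $W$, and let $r(W)$ be its dimension. For $W\ge1$,
$$r(W)=\frac{W^2}{2k}+O_k(W),\quad \sum_{i+kj\le W}i=\frac{W^3}{6k}+O_k(W^2),\quad\sum_{i+kj\le W}j=\frac{W^3}{6k^2}+O_k(W^2).\tag{2}$$

## 3. Points on one curve

In this section $G\in\mathbb Q[d,s]$ is irreducible over $\mathbb Q$ and has weight at most $W_0$. The set $\mathcal T\subset\mathcal P$ consists of $T$ points at which $G$ vanishes. Implied constants may depend on $k,\varepsilon,W_0$.

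By Bézout's theorem, a polynomial $F\in\mathbb Q[d,s]$ not divisible by $G$ vanishes at no more than $\deg F\cdot\deg G$ points of $\mathcal T$. So if $T>W_0^2$, the polynomials of degree at most $\deg G$ that vanish on $\mathcal T$ are exactly the scalar multiples of $G$. Cramer's rule then gives a nonzero scalar multiple $G_0$ of $G$ whose coefficients are integers of size $x^{O(1)}$.

The first lemma is a form of the $p$-adic determinant method of [HB1].

**Lemma 4.** *Suppose $T\ge x^\varepsilon$. Let $F_1,\dots,F_\rho\in\mathbb Z[1/q][d,s]$ have weight at most $W$, be linearly independent over $\mathbb Q$ modulo $G$, and take integer values on $\mathcal T$. Then there are $P_1,\dots,P_\rho\in\mathcal T$ with*
$$|\det(F_i(P_j))|\gg_W T^{\rho(\rho-1)/2}.$$

*Proof.* Let $G_1$ be a nonzero first partial derivative of $G_0$. It is not divisible by $G$, so it vanishes at only $O(1)$ points of $\mathcal T$.

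Let $c>0$ be a small constant. Since $cT\ge x^{\varepsilon/2}$, a nonzero integer of size $x^{O(1)}$ has $O(1)$ prime factors in $(cT,2cT]$. The number of primes in this interval tends to infinity with $x$. By averaging, one such prime $p$ satisfies $p\nmid qG_1(P)$ for at least $T/2$ points $P\in\mathcal T$.

In particular $G_0$ is nonzero modulo $p$, so it has at most $W_0p$ zeros in $\mathbb F_p^2$. Hence at least $1/(4cW_0)$ of these points lie in a single class modulo $p$. Choose $c$ so that this number exceeds $WW_0$. By Bézout's theorem, no nontrivial linear combination of the $F_i$ vanishes at all points of this class. We can therefore choose $P_1,\dots,P_\rho$ in the class so that $\det(F_i(P_j))$ is a nonzero integer.

Since $p\nmid G_1(P_1)$, the $p$-adic implicit function theorem applies. On this class of points of the curve, one coordinate is a power series over $\mathbb Z_p$ in $z$, where $z$ is the other coordinate minus its value at $P_1$. As $p\nmid q$, we obtain
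$$F_i(P_j)=f_i(z_j),\qquad f_i\in\mathbb Z_p[[z]],\quad z_j\in p\mathbb Z.$$
By multilinearity, the determinant is a convergent $\mathbb Z_p$-linear combination of determinants $\det(z_j^{e_i})$ with distinct exponents $e_i\ge0$. Each of these is divisible by $p^{\rho(\rho-1)/2}$. The lemma follows because $p>cT$. ∎

**Lemma 5.** *We have $T\ll x^\varepsilon(H^{1/k}+E)$.*

*Proof.* We may assume $T\ge x^\varepsilon$. Let $N=\lceil2/\varepsilon\rceil$, and consider the $\rho=kN$ polynomials $d^iv^j$ with $0\le i<k$ and $0\le j<N$.

If they are linearly independent modulo $G$, then Lemma 4 gives
$$T^{\rho(\rho-1)/2}\ll x^\rho H^{\rho(N-1)/2}.$$
Hence $T\ll x^{2/(\rho-1)}H^{1/k}\le x^\varepsilon H^{1/k}$.

Suppose instead that they are dependent modulo $G$. The polynomials $d^in^j$ span the same space, so there is a nontrivial relation
$$\sum_{i<k,\ j<N} c_{ij}d^in^j=0\quad\text{on }\mathcal T.$$
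By Cramer's rule we may take the $c_{ij}$ to be integers of size $x^{O(1)}$. Choose $c_{i_0j_0}\ne0$ with $j_0$ minimal, and then with $i_0$ minimal. Divide the relation by $d^{i_0}n^{j_0}$. Since $d^k\mid n$ and $i_0<k$, every other term is then a multiple of $d$. Thus $d\mid c_{i_0j_0}$ for every $(d,s)\in\mathcal T$. The divisor bound and (1) give $T\ll x^\varepsilon E$. ∎

**Lemma 6.** *If $G$ has weight less than $2k$, then $T\ll x^\varepsilon E$.*

*Proof.* We may assume $T>W_0^2$. By the hypothesis, $G_0=A_1(d)s+A_0(d)$ with $A_0,A_1\in\mathbb Z[d]$.

If $A_1=0$, there are $O(1)$ values of $d$. If $A_1$ is nonconstant, then $A_0$ and $A_1$ are coprime in $\mathbb Q[d]$. At each point of $\mathcal T$, the integer $A_1(d)$ divides $A_0(d)$. It therefore divides their resultant, which is a nonzero integer of size $x^{O(1)}$. So there are $O(x^\varepsilon)$ values of $d$. In both cases (1) completes the proof.

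It remains to treat the case where $A_1$ is a nonzero constant. On $\mathcal T$ we then have $s=f(d)$ and $v=g(d)$, where
$$f(d)=-A_0(d)/A_1,\qquad g(d)=(d^kf(d)-a)/q.$$
Here $f\neq0$, so $g$ is nonconstant. The coefficients of $f$ and $g$ have the common denominator $N=q|A_1|\le x^{O(1)}$.

For each value of $d$ that occurs and each prime $p\mid N$, record a root of $g$ in $\overline{\mathbb Q}_p$ nearest to $d$. Do the same for $f$ if $f$ is nonconstant. These records split the values of $d$ into $O(1)^{\omega(N)}\ll x^\varepsilon$ classes, where $\omega(N)$ is the number of prime factors of $N$. It suffices to show that each class $\mathcal C$ has $O(E)$ elements.

Assume $\#\mathcal C\ge2$, and let $\ell\ge1$ be the greatest common divisor of the differences of elements of $\mathcal C$. We claim that
$$\ell f'(d)\in\mathbb Z\quad\text{and}\quad\ell g'(d)\in\mathbb Z\qquad(d\in\mathcal C).\tag{3}$$
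Only integrality at primes $p\mid N$ needs checking. Let $\xi$ be the root of $g$ recorded at $p$. Some two elements of $\mathcal C$ are at $p$-adic distance $|\ell|_p$. So one of them, say $d_1$, has $|d_1-\xi|_p\ge|\ell|_p$. Since $\xi$ is a nearest root, the same inequality holds for all the roots $\xi_i$ of $g$. As $g(d_1)\in\mathbb Z$, the polynomial
$$g(d_1+\ell y)=g(d_1)\prod_i\Big(1+\frac{\ell y}{d_1-\xi_i}\Big)$$
has $p$-integral coefficients. Differentiating in $y$ and evaluating at the integer $y=(d-d_1)/\ell$ proves the claim for $g$. The same argument works for nonconstant $f$, and the claim is trivial for constant $f$.

Now
$$q\,\ell g'(d)=d^{k-1}\big(k\ell f(d)+d\,\ell f'(d)\big).$$
By (3) and $(d,q)=1$, we get $d^{k-1}\mid\ell g'(d)$ for $d\in\mathcal C$. So, apart from $O(1)$ zeros of $g'$, the class $\mathcal C$ lies in
$$\{z\in\mathbb R:\ 0\le g(z)\le H,\ \ |g'(z)|\ge D^{k-1}/\ell\}.$$
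This set is a union of $O(1)$ intervals, each of length at most $H\ell/D^{k-1}$. Distinct elements of $\mathcal C$ differ by at least $\ell$, so $\#\mathcal C\ll E$. ∎

## 4. Hybrid boxes

Put $R=x/(qH)>1$, so that $qR=x^\lambda$. Thus $q$ measures the $p$-adic precision, and $R$ the Archimedean precision, to which $d^ks$ is known. For $0\le t\le1$ define
$$Q_t=\prod_{p^e\,\|\,q}p^{\lceil te\rceil},\qquad M_t=2^{\lceil t\log_2R\rceil}.$$
Then
$$x^{\lambda t}\le Q_tM_t\le2\operatorname{rad}(q)\,x^{\lambda t}.\tag{4}$$

Divide $[D,2D)$ into $M_t$ equal half-open intervals. A *box $B$ of level $t$* consists of one such interval $I$ and one residue class modulo $Q_t$. Let $\mathcal P(B)$ be the set of $(d,s)\in\mathcal P$ with $d$ in both. We consider only boxes with $\mathcal P(B)\ne\emptyset$. If $t'<t$, then $Q_{t'}\mid Q_t$ and $M_{t'}\mid M_t$. So each box of level $t$ lies in a unique box of level $t'$.

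Fix a box $B$ of level $t$ and a point $(d_0,s_0)\in\mathcal P(B)$. For $F\in V_W$ put
$$F^*(d,n)=d^WF(d,n/d^k).$$
This is a polynomial of degree at most $2W$ in two independent variables $d,n$. Recall that the $p$-adic Gauss norm of a polynomial is the largest $p$-adic absolute value of its coefficients, and that it is multiplicative. Define the following norms.

- $\|F\|_\infty$ is the supremum of $|F(d,n/d^k)|$ over real $d\in I$ and $n\in[a,a+qH]$. This also makes sense when $F$ has real coefficients.
- For $p\nmid q$, $\|F\|_p$ is the Gauss norm of $F(d,s)$.
- For $p\mid q$, $\|F\|_p$ is the Gauss norm of $F^*(d_0+Q_ty,\,a+qz)\in\mathbb Q[y,z]$.

The last norm does not depend on $d_0$, since changing $d_0$ translates $y$ by an integer. It does not depend on $W$, since $p\nmid d_0$. All the norms $\|\cdot\|_p$ are multiplicative.

For nonzero $F\in\mathbb Q[d,s]$, define the *height*
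$$h_B(F)=\|F\|_\infty\prod_p\|F\|_p .$$
By the product formula, the height is unchanged by rational scaling, and nonzero constants have height $1$. Every nonzero $F$ has a rational multiple that is *normalized*, meaning that $\|F\|_p=1$ for all primes $p$.

Let
$$\Lambda_W=\{F\in V_W:\ \|F\|_p\le1\text{ for all primes }p\}\subset\mathbb Z[1/q][d,s].$$
The linear map $F\mapsto F^*(d_0+Q_ty,a+qz)$ is injective and preserves integrality of coefficients. Hence $\Lambda_W$ is a lattice, and it contains $V_W\cap\mathbb Z[d,s]$ with finite index.

*Every $F\in\Lambda_W$ takes integer values on $\mathcal P(B)$.* Indeed, the values are clearly $p$-integral for $p\nmid q$. For $p\mid q$, each point of $\mathcal P(B)$ corresponds to integers $y,z$ and has $p\nmid d$.

**Lemma 7.** *Let $F,F_1\in V_W$ be nonzero.*

(a) *We have $\|FF_1\|_\infty\asymp_W\|F\|_\infty\|F_1\|_\infty$, and this also holds for real coefficients. Hence $h_B(FF_1)\asymp_Wh_B(F)h_B(F_1)$.*

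(b) *If $h_B(F)<1$, then $F$ vanishes on $\mathcal P(B)$.*

(c) *If $B$ lies in the box $B'$ of level $t'<t$, then*
$$h_{B'}(F)\ll_W\Big(\frac{Q_tM_t}{Q_{t'}M_{t'}}\Big)^{2W}h_B(F).$$

*Proof.* We have $\|F\|_\infty\asymp_WD^{-W}\sup|F^*|$, where the supremum is over the rectangle $I\times[a,a+qH]$. An affine change of variables takes this rectangle to the unit square. There, by compactness, the supremum norm is multiplicative up to constants on polynomials of bounded degree. This proves (a).

For (b), normalize $F$. Its values on $\mathcal P(B)$ are then integers of absolute value less than $1$.

For (c), recall that $F^*$ has degree at most $2W$. Enlarging $I$ by the factor $M_t/M_{t'}$ therefore multiplies $\sup|F^*|$ by $O_W((M_t/M_{t'})^{2W})$. For $p\mid q$, replacing $Q_t$ by $Q_{t'}$ multiplies the coefficient of $y^\alpha z^\beta$ by $(Q_{t'}/Q_t)^\alpha$. So $\prod_p\|F\|_p$ grows by a factor of at most $(Q_t/Q_{t'})^{2W}$. ∎

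## 5. Two volume estimates

Normalize Lebesgue measure on $V_W\otimes\mathbb R$ so that $\Lambda_W$ has covolume $1$. Put
$$\Delta_W=\frac1{\operatorname{vol}\{F:\|F\|_\infty\le1\}},\qquad u=2\lambda\sqrt{kt}.$$

**Lemma 8.** *If $0<t\le1$ and $W\ge1$, then*
$$\Delta_W\ll_{k,W} x^{(1-u)W^3/(6k^2)+O_k(W^2)}.$$

*Proof.* Write $r=r(W)$. Form a matrix with one column for each monomial $F=d^is^j$ of $V_W$, and one row for each pair $(\alpha,\beta)$ of nonnegative integers with $\alpha+\beta\le2W$. Its entry is the coefficient of $y^\alpha z^\beta$ in
$$F^*(d_0+y,a+z)=(d_0+y)^{W+i-kj}(a+z)^j .$$
This matrix has rank $r$. Its entries are integers of size $O_W(D^{W+i-kj-\alpha}x^{j-\beta})$.

Let $\Sigma$ be the least possible sum of $t\alpha+\beta$ over $r$ distinct pairs of nonnegative integers, and let
$$\Pi=\prod_{i+kj\le W}D^i(x/D^k)^j.$$

*The primes dividing $q$.* Multiply row $(\alpha,\beta)$ by $Q_t^\alpha q^\beta$. For $p^e\,\|\,q$, the condition $\|F\|_p\le1$ says that the resulting matrix maps the coefficient vector of $F$ to a $p$-integral vector. Every $r\times r$ minor of this matrix has $p$-adic valuation at least $e\Sigma$. By the Smith normal form over $\mathbb Z_p$, for each $p\mid q$,
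$$[\Lambda_W:V_W\cap\mathbb Z[d,s]]\ge q^\Sigma.$$

*The real place.* Instead multiply row $(\alpha,\beta)$ by $D^{-W}(D/M_t)^\alpha(qH)^\beta$. The rows are now linear forms in $F$, and $\|F\|_\infty$ is at most $O_W(1)$ times the largest of their absolute values. The entries are
$$\ll_W D^i(x/D^k)^jR^{-t\alpha-\beta},$$
so every $r\times r$ minor is $O_W(\Pi R^{-\Sigma})$.

Choose $r$ rows whose minor is largest in absolute value. By Cramer's rule, every other row is a combination of these with coefficients in $[-1,1]$. So, in monomial coordinates, the unit ball of $\|\cdot\|_\infty$ contains a parallelepiped of volume $\gg_WR^\Sigma/\Pi$.

*Combining the places.* The two estimates give
$$\Delta_W\ll_W\Pi\,(qR)^{-\Sigma}=\Pi\,x^{-\lambda\Sigma}.$$
By (2) and $1\le D^k\le x$, we have $\Pi=x^{W^3/(6k^2)+O_k(W^2)}$.

Comparison with the area of a triangle shows that at most $(Y+2)^2/(2t)$ pairs have $t\alpha+\beta\le Y$. So the $\nu$th smallest value of $t\alpha+\beta$, counted with multiplicity, is at least $\sqrt{2t\nu}-2$. Therefore
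$$\lambda\Sigma\ge\lambda\Big(\tfrac23\sqrt{2t}\,r^{3/2}-2r\Big)=\frac{\lambda\sqrt t}{3k^{3/2}}W^3+O_k(W^2)=\frac{uW^3}{6k^2}+O_k(W^2).\qquad∎$$

The next lemma compares this upper bound with a lower bound coming from the points on a curve.

**Lemma 9.** *Let $B$ have level $t>0$. Suppose that an irreducible polynomial $G$ of weight $m$, with $2k\le m\le W_0$, satisfies $x^{-\varepsilon}\le h_B(G)<1$. Then*
$$\#\mathcal P(B)\ll_{k,\varepsilon,W_0} x^\varepsilon\big(1+x^{(1-u)/(2k)}\big).$$

*Proof.* Implied constants may depend on $k,\varepsilon,W_0$. Put $T=\#\mathcal P(B)\le x^2$, and assume $T\ge x^\varepsilon$. By Lemma 7(b), $G$ vanishes on $\mathcal P(B)$. Normalize $G$, so that $\|G\|_\infty\ge x^{-\varepsilon}$.

Let $U\ge m$ be an integer, and put $\rho=\rho(U)=r(U)-r(U-m)$. We claim that
$$\Delta_U\gg_U x^{-\varepsilon r(U-m)}\;T^{\rho(\rho-1)/2}\;\Delta_{U-m}.\tag{5}$$

The norms $\|\cdot\|_p$ are multiplicative, so the elements of $\Lambda_U$ divisible by $G$ form the lattice $G\Lambda_{U-m}$. This sublattice is therefore primitive. Extend a basis of it to a basis of $\Lambda_U$ by adding $F_1,\dots,F_\rho$. These polynomials are linearly independent modulo $G$. Lemma 4 gives $P_1,\dots,P_\rho\in\mathcal P(B)$ with
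$$|\det(F_i(P_j))|\gg_UT^{\rho(\rho-1)/2}.$$

Write each $F\in V_U\otimes\mathbb R$ as
$$F=GF_0+\sum_{i=1}^\rho c_iF_i,\qquad F_0\in V_{U-m}\otimes\mathbb R,\quad c\in\mathbb R^\rho .$$
The normalized measure for $F$ is the product of the normalized measure for $F_0$ and Lebesgue measure for $c$.

Suppose $\|F\|_\infty\le1$. Then $|\sum_ic_iF_i(P_j)|\le1$ for all $j$, which confines $c$ to a set of volume $O_U(T^{-\rho(\rho-1)/2})$. For fixed $c$, any two admissible choices $F_0,\widetilde F_0$ satisfy $\|G(F_0-\widetilde F_0)\|_\infty\le2$. By Lemma 7(a), $\|F_0-\widetilde F_0\|_\infty\ll_Ux^\varepsilon$. So the admissible $F_0$ form a set of volume $O_U(x^{\varepsilon r(U-m)}/\Delta_{U-m})$. Fubini's theorem now gives (5).

Let $W$ be a large multiple of $m$, and apply (5) for $U=m,2m,\dots,W$. There are $\lfloor w/k\rfloor+1$ monomials of weight exactly $w$, so $\rho(U)=mU/k+O(1)$. Summing over these values of $U$ and using (2),
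$$\sum_U r(U-m)=\frac km\cdot\frac{W^3}{6k^2}+O(W^2),\qquad \sum_U\frac{\rho(U)(\rho(U)-1)}2=m\cdot\frac{W^3}{6k^2}+O(W^2).$$
Since $\Delta_0=1/2$, we obtain
$$\Delta_W\gg_W\big(x^{-\varepsilon k/m}\,T^m\big)^{W^3/(6k^2)}x^{-O(W^2)}.$$
Comparing this with Lemma 8 gives
$$T^m\ll_W x^{1-u+\varepsilon k/m+O(1/W)},$$
where the constant in $O(1/W)$ does not depend on $W$. Choose $W$ so that this term is at most $\varepsilon/2$. As $m\ge2k$, we conclude that $T^{2k}\le T^m\ll x^{1-u+\varepsilon}$. ∎

## 6. Proof of Theorem 3

Implied constants now depend only on $k$ and $\varepsilon$.

**Step 1: small boxes admit a polynomial of small height.** Let
$$t_*=\frac{1+\varepsilon}{4k\lambda^2}.$$
Since $\lambda\ge\frac12$, we have $t_*\le(1+\varepsilon)/k<1$. At level $t_*$ we have $u=\sqrt{1+\varepsilon}>1$. By Lemma 8, we can choose $W_0=W_0(k,\varepsilon)$ so that $\Delta_{W_0}\ll x^{-1}$ for every box of level $t_*$.

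Call a box $B$ *covered* if some irreducible $G$ of weight at most $W_0$ has $h_B(G)<1$.

Every box $B$ of level $t_*$ is covered. Indeed, Minkowski's theorem gives a nonzero $F\in\Lambda_{W_0}$ with
$$h_B(F)\le\|F\|_\infty\ll x^{-1/r(W_0)}.$$
For large $x$, this $F$ is nonconstant. By Lemma 7(a), one of its irreducible factors has height less than $1$.

**Step 2: stop at the first covered box.** Put
$$J=\lceil8W_0/\varepsilon\rceil,\qquad\kappa=1/J,\qquad t_j=jt_*/J\quad(0\le j\le J).$$
Each point of $\mathcal P$ lies in a nested sequence of boxes of levels $t_0,\dots,t_J$. Select the first covered box in this sequence. We claim that every selected box $B$ of level $t=t_j$ satisfies
$$\#\mathcal P(B)\ll x^\varepsilon\Big(E+\min\big\{H^{1/k},\,x^{(1-u)/(2k)}\big\}\Big),\qquad u=2\lambda\sqrt{kt}.\tag{6}$$

Let $G$ be a polynomial showing that $B$ is covered. It vanishes on $\mathcal P(B)$ by Lemma 7(b).

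- If $j=0$, then $u=0$ and $H^{1/k}\le x^{1/(2k)}$. So (6) is Lemma 5.
- If $G$ has weight less than $2k$, then (6) follows from Lemma 6.
- Otherwise, the box $B'$ of level $t_{j-1}$ containing $B$ is not covered. By Lemma 7(c) and (4),
$$1\le h_{B'}(G)\ll\big(x^{\kappa+1/J}\big)^{2W_0}h_B(G)\le x^{\varepsilon/2}h_B(G).$$
Thus $h_B(G)\ge x^{-\varepsilon}$ for large $x$. Lemmas 5 and 9 together give (6).

**Step 3: sum over the boxes.** We have $\lambda t=u^2/(4k\lambda)$ and $\kappa\le\varepsilon$. So, by (4), there are $O(x^{u^2/(4k\lambda)+\varepsilon})$ boxes of level $t$. Recall that $u^2\le1+\varepsilon$ and $H=x^{1-\lambda}$. By (6), the number of points in the selected boxes of level $t$ is
$$\ll x^{2\varepsilon}\Big(E\,x^{(1+\varepsilon)/(4k\lambda)}+x^{\Phi(u)/(4k\lambda)}\Big),$$
where
$$\Phi(u)=u^2+\min\{4\lambda(1-\lambda),\ 2\lambda(1-u)\}.$$
There are three cases.

- If $0\le u\le2\lambda-1$, then $\Phi(u)\le(2\lambda-1)^2+4\lambda(1-\lambda)=1$.
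- If $2\lambda-1\le u\le1$, then $\Phi(u)\le u^2+(1+u)(1-u)=1$.
- If $u\ge1$, then $\Phi(u)\le u^2\le1+\varepsilon$.

Summing over the $J+1$ levels gives $\#\mathcal P\ll E\,x^{1/(4k\lambda)+3\varepsilon}$. Replacing $\varepsilon$ by $\varepsilon/3$ proves Theorem 3, and with it Theorem 1. ∎

## 7. Moments of gaps

Let $n_1<n_2<\cdots$ be the squarefree numbers. A problem of Erdős asks for which $\gamma\ge0$ there is a constant $C(\gamma)>0$ with
$$\sum_{n_{i+1}\le x}(n_{i+1}-n_i)^\gamma\sim C(\gamma)x.\tag{7}$$
Building on work of Huxley, Chan [Ch] proved (7) for $\gamma<3.75$.

**Corollary 10.** *The asymptotic formula (7) holds for $0\le\gamma<3.8$.*

*Proof.* Let $T(H,P)$ be the largest number of integers divisible by $p^2$ for some prime $p\in[P,2P)$, in any interval $(y,y+H]\subset[x/2,x]$. We use the following reduction from [Ch, Lemma 1 and the first paragraph of §4]. For $3\le\gamma<3.8$, formula (7) holds provided that, for large $x$,
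$$T(H,P)<\frac H{64\gamma\log H}$$
for all powers of two $H,P$ satisfying
$$x^{3/(8\gamma-13)}(\log x)^{-22}<H\le C_0x^{1/5}\log x,\qquad \tfrac14H\log H\le P\le H^\gamma\log H.$$
Here $C_0$ is an absolute constant.

In this range $H>x^{1/6}$ and $P\ge H$ for large $x$. Theorem 3 with $k=2$, $q=1$ and $D=P$ gives $T(H,P)\ll x^{5/32+\varepsilon}$. Since $5/32<1/6$, the required inequality holds. ∎
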